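\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\operatorname{D}}
\renewcommand{\SS}{\operatorname{SS}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\msh}{\mu sh}
\newcommand{\mP}{\mu Perv}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\newcommand{\eps}{\varepsilon}

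\title{\textbf{Microlocal perverse sheaves on\\ special Lagrangian varieties}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every exact special Lagrangian integral current, whatever its singularities, carries an abelian stack of branes. This stack is the heart of a $t$-structure on microsheaves which is defined by a condition at the smooth points only. It contains the microlocal perverse sheaves of Andronikof and Waschkies as the case of complex Lagrangians. The proof uses neither complex analysis nor stratifications. It rests on the fact that the singular set has capacity zero.
\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{W}, following Andronikof \cite{An}, Waschkies constructed the stack of microlocal perverse sheaves on the projective cotangent bundle of a complex manifold (see also \cite{GMV}). Its objects are microsheaves on complex Lagrangian varieties whose microstalks at the smooth points lie in degree zero. The delicate point is that they form an abelian category. This is proved by moving the variety into generic position, where ordinary perverse sheaves are available. C\^ot\'e, Kuo, Nadler and Shende extended the construction and the Riemann--Hilbert correspondence to complex contact manifolds \cite{CKNS1,CKNS2}. They left open whether the same definition gives a $t$-structure on a general exact complex symplectic manifold.

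The programme of Thomas--Yau and Joyce \cite{TY,Jo} suggests a much more general phenomenon. It predicts that special Lagrangian branes of a fixed phase, singular ones included, form an abelian category. Complex Lagrangians are special for a suitable almost complex structure, so the theorem of Waschkies is one case of the local form of this prediction. Categories attached to singular supports are also the starting point of the conjectural picture of \cite{HKKP}. On the Floer theoretic side, Kapota and Solomon \cite{KaS} derive Joyce's abelian category from conjectures on a geometric evolution, which they treat for the two-torus. To our knowledge there is no general result for singular special Lagrangians. The method of \cite{W} does not apply to them. There are no perverse sheaves to reduce to, and a special Lagrangian current is not known to admit a locally finite stratification or to have unique tangent cones.

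We prove the local form of the prediction in all dimensions and for arbitrary singularities. Call a closed set $\Lambda$ a special Legendrian variety if it is a smooth Legendrian of constant phase outside a set of codimension two (Definition \ref{special}). Every exact special Lagrangian integral current lifts to such a set. Our main result, Theorem \ref{main}, is the following.

\begin{quote}\itshape
On a special Legendrian variety $\Lambda$, the microsheaves whose microstalks at the smooth points lie in degrees $\leqs0$, and those whose microstalks lie in degrees $\geqs0$, form a $t$-structure. Its heart $\mP_\Lambda$ is an abelian stack on which the microstalks are exact and conservative. There is no nonzero morphism from an object of larger phase to an object of smaller phase.
\end{quote}

The theorem concerns microsheaves on a given support. It does not involve holomorphic discs, and it does not assert the existence of special Lagrangians.

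The idea is to move a microsheaf off its support by a positive isotopy, while leaving behind the part of positive degree. An obstruction arises whenever the moving part crosses $\Lambda$. It vanishes if the moving part has the larger phase, and subharmonic Hamiltonians increase the phase. Since the singular set has capacity zero, we can take Hamiltonians which vanish near it and which nevertheless, in the limit, displace a given singular point.

Several ingredients come from earlier work. The inequality between phase and index is that of \cite{TY,Jo}. Separating two copies of a Legendrian is the doubling construction of Guillermou \cite{G} and Nadler--Shende \cite{NS}. Colimits along positive isotopies were studied by Kuo \cite{Ku}, and lenses are used as test objects by Guillermou--Viterbo \cite{GV}. Riesz potentials were used to remove singularities of solutions of nonlinear equations by Harvey--Lawson \cite{HL2}.

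The paper is organized in this way.

\textbf{Section 2} computes the variation of the phase and introduces special Legendrian varieties.

\textbf{Section 3} deals with smooth Legendrians. We prove a vanishing criterion, and we split a microsheaf between two nearby Legendrians according to degree.

\textbf{Section 4} shows that a micro-support cannot have too small a Lagrangian projection.

In \textbf{Section 5} we construct the isotopy by potential theory.

In \textbf{Section 6} we prove the main theorem.

\textbf{Section 7} gives applications: stability conditions, a vanishing theorem for wrapped Floer cohomology, the question of \cite{CKNS1}, and limits of smooth branes.

\textbf{Appendix A} lists the results of microlocal sheaf theory that we use.

\section{Special Legendrian varieties}

\subsection{Notations}

We fix a field $k$ and an integer $n\geqs2$. Let $(V,\alpha)$ be a contact manifold of dimension $2n+1$ and put $\xi=\ker\alpha$. We fix a complex structure $J$ on $\xi$, compatible with $d\alpha$ and invariant under the Reeb flow, and a nowhere vanishing smooth section $\varpi$ of $\bigwedge^{n,0}\xi^*$. No integrability is assumed.

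A \emph{phase} of a Lagrangian plane $P\subset\xi_q$ is a real number $\theta$ such that $e^{-i\theta}\varpi|_P$ is real. A \emph{grading} of a Legendrian submanifold is a continuous choice of phases of its tangent planes. Gradings are carried along isotopies by continuity. The contact vector field $X_H$ of a function $H$ is defined by $\alpha(X_H)=H$. An isotopy is \emph{non-negative} if $\alpha$ is non-negative on its velocity.

Locally $V$ is a Darboux box
$$\Omega=N\times I\subset\R^{2n}\times\R,\qquad \alpha=dt-y\,dx,$$
where $N$ is a ball with coordinates $z=(x,y)$ and $I$ is an interval. We take $\Omega$ relatively compact in a larger box. We regard it as an open subset of the cosphere bundle of $\R^{n+1}\ni(x,t)$. The metric $d\alpha(\cdot,J\cdot)$ descends to a Riemannian metric $g_z$ on $N$. The \emph{graph} of a function $f(x)$ is the Legendrian $j^1f=\{y=df,\ t=f\}$.

\subsection{Variation of the phase}

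\begin{lemma}\label{variation}
On a Darboux box there are bounded coefficients $b(P)$, $c(P)$ such that under the flow of any Hamiltonian $H$ the phase of a Lagrangian plane $P$ varies at the rate
$$\dot\theta=\cL_PH+c(P)H,\qquad \cL_PH=\sum_{i=1}^nD^2H(e_i,e_i)+\langle b(P),dH\rangle .$$
Here $(e_i)$ is an orthonormal basis of $P$ and $D^2H$ is the Hessian in the coordinates $(z,t)$.
\end{lemma}
\begin{proof}
The rate is a linear function of the $2$-jet of $H$ at the base point $q$, depending smoothly on $P$. So we may assume that $H$ and $dH$ vanish at $q$. The flow then fixes $q$ and acts on $\xi_q$ by the linear Hamiltonian flow of $S=D^2H|_{\xi_q}$. In unitary coordinates with $P=\R^n$, the image of $P$ at time $s$ is the graph of $sS|_P+O(s^2)$. Its phase has therefore changed by $\arg\det(1+isS|_P)+O(s^2)$, which is $s\operatorname{tr}S|_P+O(s^2)$.
\end{proof}

The planes tangent to graphs at a given point are indexed by symmetric matrices $A$. They form a contractible set, so they admit a continuous phase $\theta_0(A)$.

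\begin{lemma}\label{index}
If $A-A'$ is nondegenerate with $d$ positive eigenvalues, then
$$\pi(d-n)<\theta_0(A)-\theta_0(A')<\pi d.$$
\end{lemma}
\begin{proof}
Let $S\geqs0$ have rank one. By the preceding computation $\theta_0(A'+sS)$ is strictly increasing in $s$. As $s$ runs through $\R\cup\{\infty\}$ the planes describe a generator of the fundamental group of the Lagrangian Grassmannian, so the total increase is $\pi$. Now write $A-A'$ as a sum of $d$ positive and $n-d$ negative forms of rank one.
\end{proof}

\subsection{Definition and examples}

We denote by $\cH^d$ the $d$-dimensional Hausdorff measure.

\begin{defi}\label{special}
A closed subset $\Lambda\subset V$ is a \textbf{special Legendrian variety of phase $\vartheta$} if $V$ is covered by Darboux boxes $N\times I$ with the following property. There is a closed set $Y\subset N$ of $\sigma$-finite $\cH^{n-2}$-measure such that, in $(N\setminus Y)\times I$, the set $\Lambda$ is a smooth Legendrian submanifold graded by the constant $\vartheta$.
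\end{defi}

We write $\Lambda_\reg$ for the set of points near which $\Lambda$ is a smooth Legendrian. In a box, the projection $\Lambda_\reg\to N$ is an immersion. Hence the part of $\Lambda_\reg$ lying over a closed $\cH^n$-null set is nowhere dense. In particular $\vartheta$ grades all of $\Lambda_\reg$.

\begin{ex}\label{currents}
Let $M$ be a K\"ahler manifold with K\"ahler form $d\lambda$ and a holomorphic volume form $\varpi$, and put $V=M\times\R$, $\alpha=dt+\lambda$. Let $T$ be a special Lagrangian integral current without boundary, of phase $\vartheta$ \cite{HL1}. It minimizes mass for a conformal metric. By the theorem of De Lellis, Minter and Skorobogatova \cite[Theorem 1.1]{DMS}, which refines that of Almgren, its singular set $Y$ is countably $(n-2)$-rectifiable. Call $T$ \emph{exact} if $-\lambda$ has a primitive on its regular part. The closure in $V$ of the graph of such a primitive is then a special Legendrian variety.
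\end{ex}

\begin{ex}\label{complex}
Let $(M,\lambda)$ be an exact complex symplectic manifold of complex dimension $n=2m$. Put $V=M\times\R$ and $\alpha=dt+\operatorname{Re}\lambda$. A reduction of the structure group to $Sp(m)$ gives almost complex structures $I,J,K$ with $d\lambda=\omega_J+i\omega_K$. The form $\varpi=(\omega_K+i\omega_I)^m$ has type $(n,0)$ for $J$, and it restricts to $i^m\omega_I^m$ on complex Lagrangian planes. So if $Z\subset M$ is a complex Lagrangian variety on which $\lambda$ vanishes, then $Z\times\{0\}$ is a special Legendrian variety of phase $m\pi/2$.
\end{ex}

\section{Microsheaves on smooth Legendrians}

In Sections 3 to 5 we work in a Darboux box $\Omega$. A \emph{sheaf} is an object of the unbounded derived $\infty$-category of sheaves of $k$-vector spaces on $\R^{n+1}$. Its micro-support $\SS$ is taken in the cosphere bundle. A morphism is an \emph{isomorphism on} a set if the micro-support of its cone avoids that set.

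\subsection{Microstalks and lenses}

Fix a continuous phase $\theta_0$ for all planes tangent to graphs. A \emph{chart} is a compactly supported contact isotopy of $\Omega$, regarded as a change of coordinates. It acts on sheaves by (A3). Transporting $\theta_0$ back along the isotopy, we obtain a grading, again written $\theta_0$, of the Legendrians which are graphs in that chart. Lemma \ref{index} is linear algebra and holds in every chart. Finitely many Legendrian germs through a point are graphs in a common chart.

Put $E_f=k_{\{t\geqs f(x)\}}$, so that $\SS(E_f)=j^1f$. Let $L$ be a graded Legendrian and suppose that $\SS(F)\subset L$ near $q\in L$. In some chart $L=j^1f$ near $q$, with grading $\theta_0+\nu\pi$ for an integer $\nu$. The \emph{microstalk} $m_q(F)\in\D(k)$ is defined by
$$F\simeq m_q(F)\otimes E_f[\nu]\quad\text{microlocally at }q.$$
By (A4) it does not depend on the chart, up to isomorphism, and it is locally constant along $L$. Lowering the grading by $\pi$ replaces $m_q(F)$ by $m_q(F)[1]$.

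\begin{defi}
A \textbf{lens} consists of a chart, an integer $\nu$, and smooth functions $f_0\leqs f_1$ on a ball of $\R^n$ such that $f_1-f_0$ has compact support. Put $f_s=(1-s)f_0+sf_1$. The \emph{sweep} of the lens is the family of the graphs $j^1f_s$ over $\supp(f_1-f_0)$, for $0\leqs s\leqs1$. It is required to lie in $\Omega$ and is graded by $\theta_0+\nu\pi$. Its members for $s=0,1$ are the \emph{bottom} and the \emph{top}. We use the letter $\ell$ both for the lens and for the sheaf $k_{\{f_0\leqs t<f_1\}}[\nu]$.
\end{defi}

\begin{lemma}\label{lens}
Let $\ell$ be a lens.
\begin{itemize}
\item[(i)] Let $W$ be a compactly supported sheaf whose micro-support lies in the union of the top and the bottom. Then $W$ is the extension by zero of a locally constant complex on $\{f_0\leqs t<f_1\}$. Its stalks are the $m_q(W)[\nu]$, for $q$ in the bottom.
\item[(ii)] Suppose that $\SS(F)\subset j^1f_0$ near the sweep. There is a non-negative isotopy $\chi$, supported near the sweep and carrying the bottom to the top, with $\fib(F\to\chi F)\simeq M\otimes\ell$. Here $M$ is the microstalk of $F$.
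\end{itemize}
\end{lemma}
\begin{proof}
(i) The sheaf $W$ is locally constant off the two hypersurfaces $t=f_0$ and $t=f_1$. So it vanishes below the first and above the second. Over $\{f_0<f_1\}$ these hypersurfaces are disjoint and only their upward conormals occur, which gives the stated form. For any other $x$, the restriction of $W$ to the line $\{x\}\times\R$ is non-characteristic. It is supported at one point and has no downward covector in its micro-support, so it vanishes.

(ii) Take the Hamiltonian $f_1-f_0$, cut off near the sweep. By (A3), part (i) applies to $W=\fib(F\to\chi F)$. The map $W\to F$ is an isomorphism along $j^1f_0$ over $\{f_0<f_1\}$. The local system of microstalks of $F$ is defined on a whole ball, so it is constant.
\end{proof}

In (ii) it is understood that $\SS(F)\subset j^1f_0$ near the graph of $f_0$ over the whole ball. This will always be the case.

\subsection{A vanishing criterion}

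In this subsection $\ell$ is a lens and $B$ is a sheaf. We assume that near the sweep $\SS(B)$ is contained in a closed graded Legendrian submanifold $L$.

\begin{lemma}\label{morse}
Suppose that the top and the bottom avoid $L$ and that the sweep is transverse to $L$. Then $\RHom(\ell,B)$ is an iterated extension of complexes $m_q(B)[-\mu_q]$, one for each of the finitely many intersection points $q$. The integers $\mu_q$ satisfy
$$\pi(\mu_q-n)<\theta_{\mathrm{sweep}}(q)-\theta_L(q)<\pi\mu_q.$$
\end{lemma}
\begin{proof}
By (A5), the contribution of $q\in j^1f_s\cap L$ is the complex of microlocal morphisms at $q$ from $E_{f_s}[\nu]$ to $B$. We may compute it in a chart in which the two Legendrians are graphs $j^1f$ and $j^1g$, with gradings $\theta_0+\nu'\pi$ and $\theta_0+\nu''\pi$. By transversality $f-g$ has a nondegenerate critical point, with $d$ positive eigenvalues say. Near this point $\{f>g\}$ has the homotopy type of $S^{d-1}$. So the stalk of $\mathrm R\Gamma_{\{t\geqs f\}}E_g$ is $k[-d]$, and $\mu_q=d+\nu'-\nu''$. Now apply Lemma \ref{index}.
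\end{proof}

\begin{prop}\label{vanishing}
Suppose that the microstalks of $B$ along $L$ lie in $\D^{\geqs0}(k)$, and that $\theta_{\mathrm{sweep}}>\theta_L$ wherever the sweep meets $L$. Then $\RHom(\ell,B)\in\D^{\geqs1}(k)$.
\end{prop}
\begin{proof}
For a small affine function $a(x)$, let $\ell_a$ be the lens defined by $f_0-a$ and $f_1-a$. By compactness it still satisfies the phase inequality. For fixed $s$ the map $(x,a)\mapsto j^1(f_s-a)(x)$ is a submersion. Hence Lemma \ref{morse} applies to $\ell_a$ for almost all $a$, and all $\mu_q$ are at least $1$. Choose such functions $a_i$ decreasing to $0$ on the ball. Then $\ell=\varinjlim\ell_{a_i}$, and $\D^{\geqs1}(k)$ is stable under limits.
\end{proof}

We say that a sheaf is \emph{built from} a family of sheaves if it is obtained from them by extensions and colimits. Suppose that $A$ is built from sheaves $M\otimes\ell$ with $M\in\D^{\leqs0}(k)$, and that each $\ell$ satisfies the hypotheses of Proposition \ref{vanishing}. Then $\RHom(A,B)\in\D^{\geqs1}(k)$, and in particular $\Hom(A,B)=0$.

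\subsection{Truncation between nearby Legendrians}

Let $\Omega^0\subset\Omega$ be open and let $L\subset\Omega^0$ be a closed graded Legendrian submanifold. We identify a neighborhood of $L$ with a neighborhood of the zero section of $J^1L$, preserving the contact forms. A function $f$ on $L$ which is small in the fine $C^2$-topology has a graph $L_f$, which is again a closed graded Legendrian of $\Omega^0$.

\begin{prop}\label{thin}
Let $f\leqs f'$ be sufficiently small and let $\SS(F)\cap\Omega^0\subset L_f$. There are morphisms $F\to G\to F'$ with the following properties.
\begin{itemize}
\item[(a)] In $\Omega^0$ we have $\SS(F')\subset L_{f'}$ and $\SS(G)\subset L_f\cup L_{f'}$. Both morphisms are isomorphisms on $\Omega^0$ outside the part of $L_f\cup L_{f'}$ lying over $\supp(f'-f)$.
\item[(b)] Over $\{f<f'\}$ they induce $\tau^{\geqs1}m(F)\simeq m(G)$ along $L_f$, and $m(G)\simeq\tau^{\leqs0}m(F')$ along $L_{f'}$.
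\item[(c)] The microstalks of $F'$ are those of $F$. There are lenses $\ell_j$ and microstalks $M_j$ of $F$ such that $\fib(F\to F')$ is built from the $M_j\otimes\ell_j$, and $\fib(F\to G)$ is built from the $\tau^{\leqs0}M_j\otimes\ell_j$.
\end{itemize}
The sweeps of the $\ell_j$ are as $C^1$-close to $L$ as we wish if $f$ and $f'$ are small enough. They are finite in number if $f'-f$ has compact support.
\end{prop}
\begin{proof}
Choose a locally finite partition of unity $(\beta_j)_{j\geqs0}$ on $L$ with compact supports. We take it so fine that $\supp\beta_j$, together with all the supports which meet it, lies in a disc which is a graph over a ball in some chart $\psi_j$. Put $f_j=f+\sum_{i<j}\beta_i(f'-f)$. For small $f,f'$, the Legendrians $L_{f_j}$ and $L_{f_{j+1}}$ define a lens $\ell_j$ in the chart $\psi_j$. Starting from $F_0=F$, Lemma \ref{lens}(ii) gives triangles
$$M_j\otimes\ell_j\to F_j\to F_{j+1},\qquad \SS(F_j)\cap\Omega^0\subset L_{f_j}.$$
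Put $A_j=\tau^{\leqs0}M_j\otimes\ell_j$ and $B_j=\tau^{\geqs1}M_j\otimes\ell_j$. We claim that
\begin{equation}\label{ext}
\Hom(A_j,B_i[1])=0\qquad\text{for }i<j.
\end{equation}
If $\supp\beta_i$ and $\supp\beta_j$ are disjoint, the sweep of $\ell_j$ avoids $\SS(B_i)$ and the claim follows from Lemma \ref{morse}. Otherwise we work in the chart $\psi_j$. There the intermediate Legendrians are graphs of an increasing family of functions, because the isotopy is non-negative. By Lemma \ref{lens}(i), $A_j$ and $B_i$ are extensions by zero from disjoint locally closed sets. After the common shift by $\nu$, we have $A_j\in\D^{\leqs0}$ and $B_i[1]\in\D^{\geqs0}$ for the standard $t$-structure. A morphism between them is a morphism of their sheaves $H^0$, and it vanishes on every stalk. This proves \eqref{ext}.

We now construct factorizations $F\to G_j\to F_j$ such that $\fib(G_j\to F_j)$ is an iterated extension of the $B_i$ with $i<j$. Put $G_0=F$. By \eqref{ext} the morphism $A_j\to F_j$ lifts to $G_j$. Let $G_{j+1}$ be the cone of a lift. It maps to $F_{j+1}$, and the octahedral axiom gives a triangle
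$$\fib(G_j\to F_j)\to\fib(G_{j+1}\to F_{j+1})\to B_j.$$

Let us check (a) and (b) for the pair $(f,f_{j+1})$, assuming them for $(f,f_j)$. A point of $L_{f_j}$ outside $L_f\cup L_{f_{j+1}}$ lies over $\{f<f_j<f_{j+1}\}$. There both $m(A_j)$ and $m(G_j)$ are identified with $\tau^{\leqs0}m(F_j)$. So $A_j\to G_j$ is an isomorphism at that point, which gives (a).

Property (b) is locally constant, so it is enough to check it on a dense subset of $\{f<f_{j+1}\}$. Outside $\supp(f_{j+1}-f_j)$ nothing has changed. Over $\{f_j<f_{j+1}\}$, the sheaves $G_j$ and $F_j$ have no micro-support on $L_{f_{j+1}}$. Along this Legendrian $m(G_{j+1})\to m(F_{j+1})$ is therefore the map $\tau^{\leqs0}M_j\to M_j$. Along $L_f$ nothing has changed over $\{f<f_j\}$. Over $\{f_j<f_{j+1}\}\setminus\supp(f_j-f)$ we have $F\simeq G_j\simeq F_j$ microlocally, so $m(G_{j+1})$ is the cone of $\tau^{\leqs0}m(F)\to m(F)$. This gives (b).

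Finally put $G=\varinjlim G_j$ and $F'=\varinjlim F_j$. The sweeps are locally finite in $\Omega^0$. By (A2) both sequences are microlocally stationary near each point of $\Omega^0$, and the assertions follow.
\end{proof}

\section{Negligible sets}

\subsection{A lower bound for the micro-support}

The following statement takes the place of the involutivity theorem for the sets that we meet, which need not be stratified.

\begin{prop}\label{negligible}
Let $Y\subset\R^{2n}$ be closed with $\cH^n(Y)=0$, and let $O\subset\Omega$ be open. If $\SS(F)\cap O\subset Y\times\R$, then $\SS(F)\cap O=\varnothing$.
\end{prop}

\begin{lemma}\label{cone}
Let $W$ be a sheaf whose micro-support consists of covectors $dt-y\,dx$ with $|y|\leqs C$. Let $I'$ be an open interval and let $Z\subset\R^n$ be closed and nowhere dense. If $W$ is locally constant on $(\R^n\setminus Z)\times I'$, then it is locally constant on $\R^n\times I'$.
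\end{lemma}
\begin{proof}
Let $\gamma=\{t\leqs-C|x|\}$. By the cut-off lemma \cite[Proposition 5.2.3 and \S3.5]{KS}, $W$ comes from the $\gamma$-topology. So there are functorial maps of stalks $W_v\to W_{v'}$ for $v'\in v+\gamma$. Moreover $W_v=\varinjlim W_{v_i}$ whenever $v_i\to v$ and $v_{i+1}\in v_i+\operatorname{Int}\gamma$.

Given $x$ and $t'<t$ in $I'$, choose such sequences of the form $(x_i,t+\eta_i)$ and $(x_i,t'+\eta_i)$ with $x_i\notin Z$. They show that $W_{(x,t)}\to W_{(x,t')}$ is an isomorphism. Now let $v'\in v+\gamma$ be close to $v$. The map $W_v\to W_{v'}$ can be composed on either side so as to give one of these vertical maps. Hence it is an isomorphism too, and $W$ is locally constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{negligible}]
Suppose that $q=(z_0,t_0)\in\SS(F)\cap O$. For $|\lambda|\leqs1$ consider
$$H=\beta(z)\rho(t)\big(1+\lambda\cdot(z-z_0)\big).$$
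The cut-off functions $\beta,\rho$ equal $1$ near $z_0,t_0$, and are chosen so that $H\geqs0$ and $\supp H\subset O$. Let $\chi$ be the flow of $H$ for a small time $s>0$ independent of $\lambda$, and put $W=\fib(F\to\chi F)$.

For $t$ in a small interval $I'\ni t_0$, the map $\chi$ covers a diffeomorphism $\bar\chi$ of $\R^{2n}$. By (A3), the part of $\SS(W)$ with $t\in I'$ lies over the compact $\cH^n$-null set $(Y\cup\bar\chi Y)\cap\supp\beta$. The projection of this set to the $x$-space is nowhere dense. By Lemma \ref{cone}, $W$ has no micro-support with $t\in I'$.

Since $\chi(q)\in\SS(\chi F)$, we obtain $\chi(q)\in\SS(F)$, and so $\bar\chi(z_0)\in Y$. As $\lambda$ varies these points fill a neighborhood of $z_0$. This is a contradiction.
\end{proof}

\section{Isotopies which increase the phase}

In this section $\Lambda$ is a special Legendrian variety of phase $0$, the box $\Omega=N\times I$ is centered at a point $p\in\Lambda$, and $Y$ is as in Definition \ref{special}. Whenever we shrink $N$, we replace $Y$ by the compact set $Y\cap\overline N$. We put
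$$\Omega^0=\Omega\setminus(Y\times I),\qquad\Lambda^0=\Lambda\cap\Omega^0.$$
This section contains no sheaf theory.

\subsection{Subharmonic Hamiltonians}

Let $\kappa(v)=e^{v-1/v}$ for $v>0$ and $\kappa(v)=0$ for $v\leqs0$. This function is smooth and convex, and $\kappa'\geqs\kappa$. Put $c_0=1+\sup|c(P)|$. We call a function $v$ \emph{admissible} if $\cL_Pv\geqs c_0$ for all Lagrangian planes $P$. For such $v$ and $H=\kappa(v)$, Lemma \ref{variation} gives
\begin{equation}\label{increase}
\dot\theta\geqs\kappa'(v)\cL_Pv+c(P)\kappa(v)\geqs H\geqs0.
\end{equation}

\begin{lemma}\label{evans}
Let $N$ be small enough. For every compact $K\subset Y$ there is a continuous function $U_K:N\to[1,\infty]$ which is infinite exactly on $K\cap N$, is smooth elsewhere, and satisfies $\cL_PU_K\leqs0$ for all $P$.
\end{lemma}
\begin{proof}
For $w\in\overline N$ let $\rho(z)=|z-w|_w$ be the distance from $w$ for the constant metric $g_w$. For a constant $A$ put
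$$\Phi(\rho)=\int_\rho^1s^{1-n}e^{As}\,ds.$$
Let $(e_i)$ be an orthonormal basis of a plane $P$ over $z$. Then $\sum d\rho(e_i)^2\leqs1+C\rho$ and $\sum g_w(e_i,e_i)\geqs n-C\rho$, for a uniform constant $C$. The Hessian of $\Phi(\rho)$ is
$$|\Phi'|\Big(\big(\tfrac n\rho-A\big)\,d\rho^2-\tfrac1\rho\,g_w\Big).$$
Enlarging $C$ to account for $b(P)$, we obtain for $\rho\leqs n/A$
$$\cL_P\Phi(\rho)\leqs|\Phi'|\Big(\big(\tfrac n\rho-A\big)(1+C\rho)-\tfrac n\rho+2C\Big)\leqs|\Phi'|\big((n+2)C-A\big).$$
Take $A=(n+2)C$, and take $N$ so small that $\rho<\min(1/2,n/A)$ throughout.

If $n\geqs3$, the kernel $\Phi(|z-w|_w)$ is comparable to the Riesz kernel $|z-w|^{2-n}$. A compact set of $\sigma$-finite $\cH^{n-2}$-measure has capacity zero for that kernel \cite[Theorem 8.7]{Ma}. By Evans' theorem \cite[Chapter III]{La}, \cite{HN}, it carries a finite measure $\sigma$ whose Riesz potential is infinite at each of its points. If $n=2$, then $K$ is countable and we take for $\sigma$ a finite measure on $K$ charging every point. In both cases put
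$$U_K(z)=1+\int_K\Phi(|z-w|_w)\,d\sigma(w).$$
This function is lower semicontinuous, hence continuous at the points where it is infinite.
\end{proof}

\subsection{Displacing a singular point}

\begin{prop}\label{isotopy}
Let $\eta>0$. After shrinking $\Omega$, there is a family $(L_s)_{s\geqs0}$ of closed graded Legendrian submanifolds of $\Omega^0$ with the following properties.
\begin{itemize}
\item[(1)] $L_0$ is the graph over $\Lambda^0$ of a strictly positive function, which can be taken arbitrarily small in the fine $C^2$-topology.
\item[(2)] $(L_s)$ is a non-negative isotopy. On bounded intervals of $s$ it has compact support in $\Omega^0$.
\item[(3)] The phase of $L_s$ is $>-\eta$ everywhere, and it is $>0$ on $L_s\cap\Lambda$.
\item[(4)] $L_s\cap\Lambda=\varnothing$ for almost all $s$.
\item[(5)] There are a neighborhood $O$ of $p$ and a compact set $Y'\supset Y$ with $\cH^n(Y')=0$, such that each point of $O\setminus(Y'\times I)$ has a neighborhood which avoids $L_s$ for all large $s$.
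\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1: the Hamiltonians.} Choose $[-a,a]\subset I$, and a smooth function $\zeta(t)\geqs0$ which vanishes near $0$ and equals $12$ for $|t|\geqs a$. For a small $r<1/3$, both $|z|^2/r^2$ and
$$v=1+|z|^2/r^2+\lambda\cdot z-\zeta(t)\qquad(|\lambda|\leqs1)$$
are admissible on $\{|z|\leqs4r\}$. Indeed $\cL_P(|z|^2/r^2)$ is bounded below by a positive multiple of $r^{-2}$, while the other terms are bounded independently of $r$. Replace $N$ by $\{|z|<4r\}$.

Let $K=Y\cap\{r\leqs|z|\leqs3r\}$. Put $u=v-\delta U_K$, where $\delta>0$ is so small that $u(p)>0$. Let $\beta(z)\geqs0$ be smooth, equal to $1$ for $|z|\leqs2r$ and to $0$ for $|z|\geqs3r$. Define
$$h_s=\beta\,\kappa(u-U_Y/s)\quad(0<s<\infty),\qquad h_0=0,\qquad h_\infty=\beta\,\kappa(u).$$
These functions are smooth and supported in $Q=\{|z|\leqs3r,\ |t|\leqs a\}$. They vanish for small $s$, and for finite $s$ their support is compact in $\Omega^0$. As $s\to\infty$ they converge to $h_\infty$ in $C^\infty_{\mathrm{loc}}(\Omega^0)$.

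In the region $|z|\geqs r$, all of them are supported in
$$\Sigma=Q\cap\{|z|\geqs r,\ \delta U_K\leqs11\}.$$
This is a compact subset of $\Omega^0$. Hence their derivatives are bounded in that region, uniformly in $s$ and $\lambda$.

\emph{Step 2: the Legendrian $L_0$.} We arrange that $L_0$ has positive phase on $L_0\cap Q$. The phase of the graph of a small function $f$ on $\Lambda^0$ is $\mathcal Df+O(|j^2f|^2)$, locally uniformly, where $\mathcal D$ is a linear operator. Since $\Lambda^0$ has constant phase, $\mathcal D(H|_{\Lambda^0})$ is the rate of Lemma \ref{variation}.

Let $Q'\subset\Omega$ be a compact neighborhood of $Q$. For $j\geqs1$ put
$$w_j=\kappa(|z|^2/r^2-U_Y+j)|_{\Lambda^0}.$$
By \eqref{increase} we have $\mathcal Dw_j\geqs w_j$. The set $Q'\cap\supp w_j$ is compact in $\Lambda^0$. On it $|j^2w_j|^2\leqs C_jw_j$, because $(\kappa')^2/\kappa$ and $(\kappa'')^2/\kappa$ are bounded near $0$. Put $f=\sum\eps_jw_j$ with $\eps_j>0$. Then $f>0$, and on $Q'$ the Cauchy--Schwarz inequality gives
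$$|j^2f|^2\leqs\sum2^j\eps_j^2C_jw_j.$$
If the $\eps_j$ decrease fast enough, then on $Q'\cap\Lambda^0$ the function $f$ is smooth and as small as required, and the phase of its graph is at least $f/2$. Outside a neighborhood of $Q$ we interpolate between $f$ and any sufficiently small positive function. The resulting graph $L_0$ satisfies (1), has phase $>-\eta/2$, and does not depend on $\lambda$.

\emph{Step 3: the isotopy.} Let $\phi_s$ be the flow of $h_s$ for a time $\eps>0$, and put $L_s=\phi_s(L_0)$. The Hamiltonian of the isotopy $s\mapsto\phi_s$ is the integral of $\partial_sh_s$ along the trajectories of $h_s$, with a positive weight. The zeros of $h_s$ are fixed points of its flow, and $\partial_sh_s>0$ where $h_s>0$. This proves (2). It also shows that the isotopy is strictly positive at every point of $L_s\cap\Lambda$, since $L_0\cap\Lambda=\varnothing$.

Take $\eps$ small, uniformly in $s$ and $\lambda$. By the bounds of Step 1, a trajectory of duration $\eps$ stays either in $\{|z|\leqs2r\}$ or in $\{|z|\geqs r\}$. Consider a non-constant one starting on $L_0$. In the first case its phase is positive at the start, and does not decrease by \eqref{increase}. In the second case it starts in the compact set $L_0\cap\Sigma$, which is disjoint from $\Lambda$. Both the point and the phase then move by $O(\eps)$, so the trajectory does not reach $\Lambda$. This proves (3).

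Near a point of $L_s\cap\Lambda$, write $L_s=j^1f_s$ and $\Lambda=j^1g$ in a chart. Then $\partial_sf_s>0$, so the equation $f_s(x)=g(x)$ defines a smooth function $s(x)$. The times at which nearby intersections occur are critical values of this function. Sard's theorem gives (4).

\emph{Step 4: the limit.} We have $\phi_\infty^{-1}(p)=p-\eps X_{h_\infty}(p)+O(\eps^2)$. The Reeb component of $X_{h_\infty}(p)$ is the positive constant $\kappa(u(p))$. Its component in $\xi_p$ is an invertible affine function of $\lambda$. So $(\eps,\lambda)\mapsto\phi_\infty^{-1}(p)$ is a local diffeomorphism for small $\eps>0$. The closure $\overline{L_0}$ in $\Omega$ is contained in $L_0\cup(Y\times I)$, and is therefore nowhere dense. We can thus choose $\eps$, $\lambda$ and a neighborhood $O$ of $p$ with
$$\phi_\infty^{-1}(O)\cap\overline{L_0}=\varnothing.$$
We may also assume that the trajectories of $h_\infty$ of duration $\eps$ which end in $O$ stay in the region where $\zeta$ vanishes identically. There $h_\infty$ depends only on $z$.

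Let $Y'$ be the union of the images of $Y$ under the Hamiltonian flow of $h_\infty(\cdot,0)$, for times in $[0,\eps]$. It is compact, of Hausdorff dimension at most $n-1$. If $q\in O\setminus(Y'\times I)$, the trajectory of $h_\infty$ ending at $q$ lies in $\Omega^0$. Hence $\phi_s^{-1}\to\phi_\infty^{-1}$ uniformly near $q$, which proves (5).
\end{proof}

\section{The abelian stack of microlocal perverse sheaves}

\subsection{Local truncation and orthogonality}

We keep the notations of Section 5. Microstalks on a special Legendrian variety are always taken at points of its regular part, with the constant grading.

\begin{prop}\label{truncation}
Let $\SS(F)\cap\Omega\subset\Lambda$. There are a neighborhood $O$ of $p$ and a morphism $F\to G$ such that $\SS(G)\cap O\subset\Lambda$, and such that $F\to G$ induces $\tau^{\geqs1}m(F)\simeq m(G)$ on $\Lambda_\reg\cap O$.
\end{prop}
\begin{proof}
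Take the family $(L_s)$ of Proposition \ref{isotopy}, with $L_0$ so close to $\Lambda^0$ that Proposition \ref{thin} applies to this pair.

For $s<s'$ close to a given $s_*$, the Legendrians $L_s$ and $L_{s'}$ are graphs over $L_{s_*}$ of small compactly supported functions $f\leqs f'$, by (2). By (3) and (4) we can therefore choose $0=s_0<s_1<\cdots$ tending to infinity such that, writing $L^j=L_{s_j}$:
\begin{itemize}
\item each $L^j$ is disjoint from $\Lambda$;
\item Proposition \ref{thin} applies to each pair $(L^j,L^{j+1})$;
\item the sweeps of the resulting lenses have phase $>0$ where they meet $\Lambda$, and phase $>\theta_{L^j}-\pi$ where they meet $L^j$.
\end{itemize}

We construct morphisms $F\to G^j\to F^j$ such that, in $\Omega^0$,
\begin{equation}\label{stage}
\begin{gathered}
\SS(F^j)\subset L^j,\qquad\SS(G^j)\subset\Lambda^0\cup L^j,\\
\tau^{\geqs1}m(F)\simeq m(G^j)\ \text{ along }\Lambda^0,\qquad m(G^j)\simeq\tau^{\leqs0}m(F^j)\ \text{ along }L^j.
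\end{gathered}
\end{equation}
For $j=0$ this is Proposition \ref{thin}.

Suppose that \eqref{stage} holds, and let $B$ be the cone of $G^j\to F^j$. Its microstalks lie in $\D^{\geqs0}(k)$ along $\Lambda^0$. The same is true along $L^j$ for the grading $\theta_{L^j}-\pi$. Apply Proposition \ref{thin} to $F^j$ and the pair $(L^j,L^{j+1})$. We obtain $F^j\to G'\to F^{j+1}$, and we put $A=\fib(F^j\to G')$. By Proposition \ref{vanishing}, applied to the Legendrian $\Lambda^0\sqcup L^j$, we have $\Hom(A,B)=0$. So $A\to F^j$ lifts to $G^j$. Let $G^{j+1}$ be the cone of a lift. It comes with morphisms
$$F\to G^j\to G^{j+1}\to G'\to F^{j+1}.$$

We check \eqref{stage} for $j+1$. Along $L^j\setminus L^{j+1}$, both $m(A)$ and $m(G^j)$ are identified with $\tau^{\leqs0}m(F^j)$. So these points do not belong to $\SS(G^{j+1})$. The map $G^j\to G^{j+1}$ is an isomorphism on $\Omega^0\setminus(L^j\cup L^{j+1})$, and in particular along $\Lambda^0$. The cone of $G^{j+1}\to G'$ is $B$, so this map is an isomorphism along $L^{j+1}\setminus L^j$. There the last condition follows from Proposition \ref{thin}(b). In the interior of $L^{j+1}\cap L^j$ nothing has changed. These two sets together are dense in $L^{j+1}$, which completes the induction.

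Put $G=\varinjlim G^j$, and let $O$ and $Y'$ be as in (5). By (5) and (A2), the sequence $G^j$ is microlocally stationary near each point of $O\setminus(Y'\times I)$. On that set we therefore have $\SS(G)\subset\Lambda$ and $\tau^{\geqs1}m(F)\simeq m(G)$. Proposition \ref{negligible}, applied on $O\setminus\Lambda$, gives $\SS(G)\cap O\subset\Lambda$. The statement on microstalks holds on a dense subset of $\Lambda_\reg\cap O$, hence on all of it.
\end{proof}

\begin{prop}\label{orthogonality}
Let $\Lambda'$ be a special Legendrian variety of phase $\vartheta'<0$. Suppose that, in $\Omega$, the sheaf $F$ has micro-support in $\Lambda$ and microstalks in $\D^{\leqs0}(k)$, and the sheaf $B$ has micro-support in $\Lambda'$ and microstalks in $\D^{\geqs0}(k)$. Then every morphism $F\to B$ factors through a sheaf whose micro-support avoids $p$.
\end{prop}
\begin{proof}
Enlarge $Y$ so that it serves for both $\Lambda$ and $\Lambda'$. Apply Proposition \ref{isotopy} with $2\eta<|\vartheta'|$. Construct $F\to F^0\to F^1\to\cdots$ as in the preceding proof, with steps so small that all sweeps have phase $>-2\eta$. Put $F^\infty=\varinjlim F^j$.

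The fibre of $F\to F^\infty$ is built from sheaves $M\otimes\ell$ with $M\in\D^{\leqs0}(k)$. By Proposition \ref{vanishing} it has no nonzero morphism to $B$. So $F\to B$ factors through $F^\infty$. By (5) and (A2) we have $\SS(F^\infty)\cap O\subset Y'\times I$, and Proposition \ref{negligible} gives $\SS(F^\infty)\cap O=\varnothing$.
\end{proof}

\subsection{The main theorem}

Let $\msh$ be the stack of microsheaves on $V$ of \cite{NS}, formed with a Maslov datum whose underlying grading is the one defined by $\varpi$. On a Darboux box it is the stack of (A1). The condition on the Maslov datum ensures that the microstalks on graded Legendrians agree from one box to another. If $V$ is open in a cosphere bundle and the vertical planes admit a continuous phase, we may take the usual stack of Kashiwara and Schapira.

For a closed set $\Lambda$, let $\msh_\Lambda$ be the substack of objects supported in $\Lambda$.

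\begin{defi}
Let $\Lambda$ be a special Legendrian variety. We denote by $\msh_\Lambda^{\leqs0}$ (resp.\ $\msh_\Lambda^{\geqs0}$) the substack of objects whose microstalks on $\Lambda_\reg$ lie in $\D^{\leqs0}(k)$ (resp.\ $\D^{\geqs0}(k)$). The stack of \textbf{microlocal perverse sheaves} on $\Lambda$ is
$$\mP_\Lambda=\msh_\Lambda^{\leqs0}\cap\msh_\Lambda^{\geqs0}.$$
\end{defi}

\begin{thm}\label{main}
Let $\Lambda\subset V$ be a special Legendrian variety of phase $\vartheta$, and let $U\subset V$ be open.
\begin{itemize}
\item[(i)] The pair $(\msh_\Lambda^{\leqs0}(U),\msh_\Lambda^{\geqs0}(U))$ is a $t$-structure on $\msh_\Lambda(U)$, and the restriction functors are $t$-exact.
\item[(ii)] $\mP_\Lambda$ is an abelian stack. The microstalks at the points of $\Lambda_\reg\cap U$ form a conservative family of exact functors on $\mP_\Lambda(U)$.
\item[(iii)] Let $\Lambda'$ be a special Legendrian variety of phase $\vartheta'<\vartheta$. Then $\RHom(F,B)\in\D^{\geqs1}(k)$ for all $F\in\msh_\Lambda^{\leqs0}(U)$ and $B\in\msh_{\Lambda'}^{\geqs0}(U)$.
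\end{itemize}
\end{thm}
\begin{proof}
Multiplying $\varpi$ by a constant, we may assume that $\vartheta=0$.

(iii) By (A1), a germ of a morphism is represented by a morphism of sheaves on a small Darboux box. Apply Proposition \ref{orthogonality} to $B[-i]$ for all $i\geqs0$. It shows that the sheaf of complexes $\mathcal Hom(F,B)$ has no cohomology sheaves in degrees $\leqs0$. Its sections over $U$ therefore lie in $\D^{\geqs1}(k)$.

(i) The variety $\Lambda$ is also special of phase $-\pi$. An object of $\msh_\Lambda^{\geqs1}$ has microstalks in $\D^{\geqs0}(k)$ for that grading. So (iii) gives the orthogonality of $\msh_\Lambda^{\leqs0}$ and $\msh_\Lambda^{\geqs1}$ on every open set. It follows that, for a given $F$, the space of triangles $A\to F\to G$ with $A\in\msh_\Lambda^{\leqs0}$ and $G\in\msh_\Lambda^{\geqs1}$ is empty or contractible on every open set. These spaces form a sheaf, which is locally non-empty by Proposition \ref{truncation}. Hence it has a section over $U$.

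(ii) The heart of a $t$-structure is abelian \cite{BBD}. It is defined by a local property inside a stack, so it is a stack. The microstalks are $t$-exact by definition. If they all vanish on $F$, then $F$ is locally supported in $Y\times I$, and $F=0$ by Proposition \ref{negligible}.
\end{proof}

\begin{remark}
It is not enough that the phase extend continuously to the singular points. In the flat model, let $\Lambda$ be the union of the graphs of $0$ and of $|x|^4$. It has one singular point, at which the phases of both branches tend to $0$. The restriction map $E_0\to E_{|x|^4}$ is microlocally nonzero at that point, but it vanishes on all microstalks. An exact conservative family of functors is faithful, so (ii) fails for this set.
\end{remark}

\section{Applications}

\subsection{Stability conditions and Fukaya categories}

Suppose that $\Lambda_\reg$ has finitely many components $\Lambda_1,\dots,\Lambda_r$, with microstalks $m_1,\dots,m_r$. Let $\msh^b_\Lambda(V)$ be the category of objects whose microstalks have finite-dimensional total cohomology.

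\begin{cor}
The category $\msh^b_\Lambda(V)$ has a bounded $t$-structure whose heart has finite length. For any $z_1,\dots,z_r$ in the upper half-plane it has a Bridgeland stability condition with central charge $Z(F)=\sum_i\chi(m_i(F))\,z_i$.
\end{cor}
\begin{proof}
By Theorem \ref{main} the $t$-structure restricts to a bounded one. On its heart, $\sum\dim m_i$ is additive and is positive on nonzero objects. The last assertion then follows from \cite[Propositions 2.4 and 5.3]{Br}.
\end{proof}

Now let $M$ be a real analytic, stably polarized Weinstein manifold of dimension $2n$, with subanalytic skeleton $\mathfrak c$ and cocores $D_i$ at its smooth Lagrangian components. By \cite[Theorem 1.4]{GPS}, the opposite of the category of perfect modules over the wrapped Fukaya category of $M$ is the category of compact objects of $\msh_{\mathfrak c}$. The cocores correspond to the objects $P_i$ which corepresent the microstalks.

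\begin{cor}
Suppose that $\mathfrak c\times\{0\}$ is a special Legendrian variety for some $(J,\varpi)$ which induces the grading of the polarization. Then the cocores can be graded so that $HW^d(D_i,D_j)=0$ for all $i,j$ and all $d>0$.
\end{cor}
\begin{proof}
We have $\Hom(P_i,B)=H^0m_i(B)=0$ for all $B\in\msh_{\mathfrak c}^{\geqs1}$. By Theorem \ref{main}(i), $P_i$ lies in $\msh_{\mathfrak c}^{\leqs0}$. Hence $\RHom(P_j,P_i)=m_j(P_i)$ lies in $\D^{\leqs0}(k)$.
\end{proof}

\subsection{Complex Lagrangians}

\begin{cor}
On any exact complex symplectic manifold, the degrees of the microstalks define a $t$-structure on the stack of microsheaves with complex Lagrangian support.
\end{cor}
\begin{proof}
Apply Theorem \ref{main} to Example \ref{complex}, and note that the union of two complex Lagrangian varieties is again one. The grading defined by $\varpi$ is the canonical grading of \cite{CKNS1}, since both come from the reduction to $Sp(m)$.
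\end{proof}

This answers the question raised in the introduction of \cite{CKNS1}. On a cotangent bundle it applies to all open sets, and not only to the $\C^\times$-conic ones. In particular the germs of perverse microsheaves at a single covector form an abelian category. The corresponding statement for $\R$-constructible representatives was announced by Andronikof and left open in \cite[\S7.2]{W}. We do not discuss the choice of such representatives here.

\subsection{Limits of smooth branes}

Degenerating smooth branes produce objects of $\mP_\Lambda$, even when their phases do not converge.

\begin{prop}
Let $\Lambda\subset\Omega$ be a special Legendrian variety of phase $0$. Let $L_i\subset\Omega$ be closed graded Legendrian submanifolds with phases in $[-\pi/2,\pi/2]$, which accumulate only on $\Lambda$ as $i\to\infty$. Let $F_i$ be sheaves with $\SS(F_i)\cap\Omega\subset L_i$ and microstalks $k$. Then
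$$F=\operatorname{cone}\Big(\bigoplus F_i\to\prod F_i\Big)$$
belongs to $\mP_\Lambda(\Omega)$. If infinitely many $L_i$ cover $\Lambda$ with nonzero degree near a point $q\in\Lambda_\reg$, then $m_q(F)\neq0$.
\end{prop}
\begin{proof}
Omitting finitely many terms does not change $F$, so $\SS(F)\cap\Omega\subset\Lambda$ by (A2).

In a chart write $\Lambda=j^1g$ near $q$. Let $b\geqs0$ be a bump function whose only critical point in $\{b>0\}$ is a nondegenerate maximum of value $1$, at the projection of $q$. For small $\eps>0$ consider the lenses $\ell$ and $\ell'$ given by the pairs
$$(g-\eps,\ g-\eps+2\eps b)\qquad\text{and}\qquad(g+\eps-2\eps b,\ g+\eps).$$
Their phases are close to $0$, and their tops and bottoms avoid $\Lambda$. After a small generic affine shift, Lemma \ref{morse} applies to $\Lambda$ and to every $L_i$. It gives
$$\RHom(\ell,F)\simeq m_q(F),\qquad\RHom(\ell',F)\simeq m_q(F)[-n].$$
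It also shows that $\RHom(\ell,F_i)$ and $\RHom(\ell',F_i)$ lie in degrees $[0,n]$.

On sheaves whose micro-support avoids that of $\ell$, the functor $\RHom(\ell,\cdot)$ is $\mathrm R\Gamma_c(\D'\!\ell\otimes\cdot)$ by \cite[Proposition 5.4.14]{KS}. So it commutes with the sum as well as with the product, once finitely many terms are omitted. The same holds for $\ell'$. Hence both $m_q(F)$ and $m_q(F)[-n]$ lie in degrees $[0,n]$, and $m_q(F)$ lies in degree $0$.

Finally, the Euler characteristic of $\RHom(\ell,F_i)$ is, up to sign, the intersection number of $L_i$ with the sweep. This number is the degree in question.
\end{proof}

\appendix

\section{Results from microlocal sheaf theory}

The basic reference is \cite{KS}. For unbounded complexes see \cite{RS,NS,Ku}.

\begin{itemize}
\item[(A1)] \emph{Microsheaves.} On an open subset of a cosphere bundle, $\msh$ is the stack of stable $\infty$-categories associated with the prestack that sends $U$ to the quotient of all sheaves by those with $\SS(F)\cap U=\varnothing$. Germs of objects are represented by sheaves. A germ of a morphism at $q$ is represented by a morphism of sheaves, after the target is replaced by a sheaf isomorphic to it near $q$. See \cite[\S6.1]{KS} and \cite{NS}.

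\item[(A2)] \emph{Limits.} The micro-support of a sum, a product or a colimit is contained in the closure of the union of the micro-supports of its terms. See \cite[Exercise V.7]{KS} and \cite[\S3]{GV}.

\item[(A3)] \emph{Isotopies.} A compactly supported contact isotopy with end point $\chi$ induces an auto-equivalence $F\mapsto\chi F$. It preserves compactness of supports, and $\SS(\chi F)=\chi(\SS F)$. If its Hamiltonian $H$ is non-negative, there is a natural morphism $F\to\chi F$, which is invertible if $\SS(F)\cap\supp H=\varnothing$. See \cite[Theorem 3.7 and Proposition 4.8]{GKS} and \cite{Ku}.

For any $F$, the fibre $W$ of $F\to\chi F$ has compact support and $\SS(W)\subset\supp H$. Indeed, if $\SS(E)\cap\supp H=\varnothing$, naturality gives $\RHom(E,W)=0$. Such sheaves $E$ detect the micro-support outside $\supp H$ by \cite[\S3]{GV}. They also include the constant sheaves on small balls away from the projection of $\supp H$.

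\item[(A4)] \emph{Smooth Legendrians.} The functor $M\mapsto M\otimes E_f$ identifies locally constant complexes with microsheaves on $j^1f$. Along a smooth Legendrian, and under isotopies, the complex $M$ changes only by the shift given by the Maslov index. Hence the microstalk on a graded Legendrian is locally constant and is invariant under (A3). See \cite[\S6.6 and \S7.5]{KS}, \cite[Part 10]{G} and \cite{NS}.

\item[(A5)] \emph{Morse lemma.} Suppose that the sweep of a lens meets $\SS(B)$ in finitely many points, none of them in the top or the bottom. Then $\RHom(k_{\{f_0\leqs t<f_1\}},B)$ is an iterated extension of the stalks of $\mathrm R\Gamma_{\{t\geqs f_s\}}B$ at these points. This is the Morse theory of the open sets $\{t<f_s\}$, based on the non-characteristic deformation lemma \cite[Proposition 2.7.2]{KS}, \cite{RS}. The stalk at the point $q$ is $\mu hom(E_{f_s},B)_q$, which is the complex of microlocal morphisms at $q$ by \cite[Theorem 6.1.2]{KS}.
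\end{itemize}

\end{document}
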